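\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\bz}{\mathbf z}
\newcommand{\bn}{\mathbf n}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fg}{\mathfrak g}
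\newcommand{\N}{\mathrm N}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}

\title[Rational points and the quadro-cubic transformation]{The Manin--Peyre conjecture for the graph of the quadro-cubic Cremona transformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The blow-up of $\PP^4$ along a genus one normal curve of degree five is a Fano fourfold with finite automorphism group. We prove Manin's conjecture for every such fourfold over every number field, with Peyre's constant and with adelic equidistribution. Each of the two contractions of the fourfold leads to a family of lattice point problems which accounts for half of the main term. The ranges of the two families meet without overlapping, and we control the shape of the lattices up to the meeting point.
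\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and main theorem}
Let $V$ be a smooth Fano variety of Picard rank $r$ over a number field $k$, with $V(k)$ Zariski dense. An adelic metric on $-K_V$ determines a height $H$ on $V(k)$ and a Tamagawa measure $\tau$ on $V(\mathbf A_k)$. The conjecture of Manin \cite{FMT,BM} predicts that, outside a thin set, the number of rational points with $H\leqslant B$ is asymptotic to $cB(\log B)^{r-1}$. Peyre \cite{Peyre} proposed a value for $c$ and asked for equidistribution with respect to $\tau$. When $V$ is $k$-rational the predicted constant is $\alpha(V)\tau(V(\mathbf A_k))$, where $\alpha(V)$ is a volume attached to the effective cone.

In dimension at least three, most known cases either have a large automorphism group or are defined by few equations in many variables. This article treats a classical family which has neither property.

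\begin{mainthm}
Let $k$ be a number field. Let $C\subset\PP^4_k$ be a smooth geometrically integral curve of genus one and degree five which lies in no hyperplane. Let $X$ be the blow-up of $\PP^4_k$ along $C$, and let $U\subset X$ be the preimage of the complement of the secant hypersurface of $C$. Fix any adelic metric on $-K_X$. Then for every Borel set $\Omega\subset X(\mathbf A_k)$ with $\tau(\partial\Omega)=0$ we have, as $B\to\infty$,
$$\#\{P\in U(k)\cap\Omega:H(P)\leqslant B\}=\left(\tfrac15\tau(\Omega)+o(1)\right)B\log B.$$
\end{mainthm}

Here $r=2$ and $\alpha(X)=\frac15$, so this is the Manin--Peyre conjecture for $X$.

\begin{remarks}\hfill
\begin{enumerate}
\item Nothing is assumed about the local or global points of $C$. If $C(k)\neq\varnothing$, the two components of $X\setminus U$ contain $\gg B^{3/2}$ and $\gg B^2$ points of height at most $B$, so both must be removed.
\item For $k=\QQ$ and $a\in\QQ^\times$ one may take the curve defined by the quadrics
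$$x_j^2+ax_{j+2}x_{j+3}-a^{-1}x_{j+1}x_{j+4},\qquad j\in\ZZ/5\ZZ.$$
Let $g$ be the vector of these forms, scaled to be integral. The theorem then counts primitive $x\in\ZZ^5$ off the secant hypersurface with $\|x\|\,\|g(x)\|^2\leqslant B\gcd(g(x))^2$. For almost all such $x$ the greatest common divisor is as large as a power of $B$.
\end{enumerate}
\end{remarks}

\subsection{The joint distribution of the two heights, and earlier results}
The quadrics through $C$ define Semple's quadro-cubic Cremona transformation, and $X\subset\PP^4\times\PP^4$ is its graph. Let $H_1,H_2$ be the standard heights on the two factors, and put
\begin{equation}\label{eq:heights}
H=H_1H_2^2,\qquad Q_1=H_1^2/H_2,\qquad Q_2=H_2^3/H_1 .
\end{equation}
Then $H$ is an anticanonical height, and $Q_1,Q_2$ are heights attached to the two exceptional divisors. From now on $H$ and $\tau$ refer to this choice.

\begin{theorem}\label{thm:joint}
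Let $0\leqslant a<b\leqslant1$, and let $\Omega$ be as in the Main Theorem. Then
$$\#\{P\in U(k)\cap\Omega:H(P)\leqslant B,\ B^a<Q_1(P)\leqslant B^b\}=\left(\tfrac{b-a}5\tau(\Omega)+o(1)\right)B\log B.$$
\end{theorem}

Thus $\log H_1/\log B$ is uniformly distributed on $[\frac15,\frac35]$, independently of the adelic position of the point.

Harmonic analysis settles Manin's conjecture for flag varieties \cite{FMT}, toric varieties \cite{BT} and compactifications of vector groups \cite{CLT2}; see \cite{Equiv} for recent work in this direction. Blow-ups of $\PP^n$ along a smooth divisor of a hyperplane \cite{CLT1} belong to this class. Many spherical Fano varieties are treated in \cite{BBDG}. None of these results applies to $X$, since the identity component of its automorphism group acts on $\PP^4$ preserving $C$ and is therefore trivial. The circle method \cite{Birch,Schindler} is far from reaching a subvariety of codimension four in $\PP^4\times\PP^4$.

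The closest earlier work is due to Bonolis, Browning and Huang \cite{BBH}, who build on Browning and Heath-Brown \cite{BHB}. They prove the conjecture over $\QQ$ for the blow-up of $\PP^3$ along a genus one quartic which is cut out by two diagonal quadrics and has no real points, under a mild coprimality hypothesis. They use congruence lattices in one range. In the other they apply the circle method to a fibration in quadrics. Our variety has no morphism onto a positive-dimensional variety of smaller dimension, and we know of no published asymptotic formula for its anticanonical counting function.

\subsection{Methods and strategy}

\subsubsection{Two families of lattices}
The projections $X\to\PP^4$ are the blow-ups of $C$ and of an elliptic scroll. A point with $Q_i\asymp Q$ lies in one of about $Q^2$ adelic neighbourhoods of a point of $C$ (for $i=1$) or of a line of the scroll (for $i=2$). We call these neighbourhoods \emph{tubes}. A tube is a normed lattice, and should contain about $B/Q^2$ points with $H\leqslant B$. So the $i$-th family is useful when $Q_i\leqslant B^{1/2}$. As $H=Q_1Q_2$, the two ranges cover everything with no room to spare.

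The division into two ranges follows \cite{BHB,BBH}. Averaging successive minima over congruence lattices is an idea found in \cite{Daniel,BBH}. We treat the infinite places and the places of bad reduction in the same way as the others, which removes all local hypotheses.

\subsubsection{The curve}
A tube around $C$ is skew only if its dual contains short vectors. These are hyperplanes of small height which meet $C$ modulo a large ideal. We count them with a loss of only a power of $\log\log Q$.

\subsubsection{The scroll}
For tubes around the scroll we count the short vectors themselves. They give points of $X$ with $Q_1\ll Q_2$, and those have already been bounded by means of the curve. This transfer is the central step of the proof. It fails for tubes whose short vectors all lie on the scroll, and we treat those separately.

\subsection{Structure of the article}
Section \ref{se:prelim} recalls the geometry of $X$. Section \ref{se:tubes} introduces tubes and states the main estimate, Theorem \ref{thm:disc}. Its two cases are proved in \S\ref{se:curve} and \S\ref{se:scroll}. In \S\ref{se:asymp} we deduce Theorem \ref{thm:joint} and the Main Theorem.

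\section{Preliminaries}\label{se:prelim}

\subsection{Notation and conventions}
The field $k$ has degree $d$, ring of integers $\cO$ and absolute discriminant $\Delta$. We write $\kappa$ for the residue of $\zeta_k$ at $1$, and $k_\infty=k\otimes\mathbb R$.

Absolute values are normalised so that the product formula holds. For finite $v$, let $\|y\|_v=\max_j|y_j|_v$ and let $q_v$ be the size of the residue field. For infinite $v$, let $d_v=[k_v:\mathbb R]$, let $\|y\|_v$ be the $d_v$-th power of the Euclidean norm, and put $q_v=2$. The Haar measure on $k_v$ gives $\cO_v$ mass $1$ for finite $v$. It is Lebesgue measure for real $v$, and twice Lebesgue measure for complex $v$.

A finite set $\Sigma$ of places is fixed in \S\ref{se:geometry}. Implied constants may depend on $k$, $C$, $\Sigma$ and on an arbitrarily small $\ve>0$. The symbols $\ll_v$ and $\asymp_v$ denote local estimates \emph{whose constants equal $1$ for $v\notin\Sigma$}. Such estimates may be multiplied over all places. We write $x\sim Q$ for $Q/2<x\leqslant Q$. Finally $\cL(Q)=(\log\log16Q)^A$, where the constant $A$ may increase from line to line.

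\subsection{The quadro-cubic transformation}\label{se:geometry}
The following facts go back to Semple \cite{Semple}; see \cite{CK,ADHPR} for modern accounts.

\begin{theorem}\label{thm:semple}
The ideal of $C$ is generated by five quadrics. They define a birational morphism $\pi_2:X\to\PP^4$, which is the blow-up of a smooth surface $S$. This surface is a $\PP^1$-bundle over a curve of genus one, and its fibres are embedded as lines. The inverse Cremona transformation is given by five cubics which generate the ideal sheaf of $S$. The exceptional divisor of $\pi_2$ is the strict transform of the secant hypersurface of $C$.
\end{theorem}

The morphism $\pi_2$ is defined over $k$. So are $S$ and its ruling, the latter being the Albanese map.

Let $\pi_1:X\to\PP^4$ be the blow-up of $C$, and put $Z_1=C$ and $Z_2=S$. Let $C_1=C$, and let $C_2$ be the base of the ruling of $S$. For $i=1,2$, the fibre of $Z_i\to C_i$ over $z$ is the projectivisation of a vector space $V_z$ of dimension $i$. Since $Z_i$ is embedded in $\PP^4$, the map $z\mapsto V_z$ embeds $C_i$ in a Grassmannian. Let $g_i$ be a vector of five forms of degree $i+1$ with $\pi_{3-i}=g_i\circ\pi_i$.

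Let $L_i=\pi_i^*\cO(1)$, and let $E_i$ be the exceptional divisor of $\pi_i$. Then $U=X\setminus(E_1\cup E_2)$, and
$$E_1=2L_1-L_2,\qquad E_2=3L_2-L_1,\qquad -K_X=5L_i-(3-i)E_i=L_1+2L_2=E_1+E_2 .$$
The divisors $E_1,E_2$ generate the effective cone, and they span a subgroup of index $5$ in $\operatorname{Pic}X=\ZZ L_1\oplus\ZZ L_2$. Hence
$$\alpha(X)=\int_{\operatorname{Eff}(X)^\vee}e^{\langle K_X,t\rangle}\,\mathrm dt=\frac15 .$$

We take for $\Sigma$ any sufficiently large finite set of places containing the infinite ones. We require that its primes generate the class group, and that all the schemes, embeddings and equations above spread out, with the same properties, over the ring of $\Sigma$-integers.

\subsection{Heights and measures}
When $i$ is fixed we identify $X\setminus E_i$ with $\PP^4\setminus Z_i$. For $P=[y]\in\PP^4(k_v)$ put
$$\delta_v(P)=\frac{\|g_i(y)\|_v}{\|y\|_v^{i+1}}\ll_v1,\qquad f_v(y)=\|y\|_v^5\,\delta_v(P)^{3-i}.$$
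For a rational point $P=[y]\notin Z_i$ we have $H_i(P)=\prod_v\|y\|_v$, and \eqref{eq:heights} gives
\begin{equation}\label{eq:HQ}
Q_i(P)=\prod_v\delta_v(P)^{-1}\gg1,\qquad H(P)=\prod_vf_v(y)=\frac{H_i(P)^5}{Q_i(P)^{3-i}}=Q_1(P)Q_2(P).
\end{equation}
The functions $f_v$ define an adelic metric on $5L_i-(3-i)E_i=-K_X$. Its local measures are $\mathrm d\omega_v=\mathrm dx/f_v(1,x)$ on the chart $y=(1,x)$, and
\begin{equation}\label{eq:tau}
\tau=\kappa^2\Delta^{-2}\prod_{v\mid\infty}\omega_v\prod_{v\nmid\infty}(1-q_v^{-1})^2\omega_v .
\end{equation}
For both values of $i$ the metrised line bundle is $L_1+2L_2$. The two identifications with $-K_X$ differ by an element of $k^\times$, so $\tau$ does not depend on $i$.

\section{Tubes and their lattices}\label{se:tubes}
Throughout this section $i\in\{1,2\}$ is fixed.

\subsection{Local distances}
For $y\in k_v^5$ and $z,z'\in C_i(k_v)$ put
$$\dist_v(y,V_z)=\min_{u\in V_z}\|y-u\|_v,\qquad \dist_v(z,z')=\max_{u\in V_z,\ \|u\|_v=1}\dist_v(u,V_{z'}).$$
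The second function is the usual distance on the Grassmannian, squared if $v$ is complex. For $v\notin\Sigma$ and $\nu\geqslant1$, it is at most $q_v^{-\nu}$ exactly when $z\equiv z'\bmod\fp_v^\nu$.

\begin{lemma}\label{le:dist}
Suppose that $C_i(k_v)\neq\varnothing$. For every $P=[y]\in\PP^4(k_v)$ there is $w_v\in C_i(k_v)$ such that
$$\dist_v(y,V_z)\asymp_v\|y\|_v\max\left(\delta_v(P),\dist_v(z,w_v)\right)\qquad\text{for all }z\in C_i(k_v).$$
If $y\in V_w$, then $w_v=w$.
\end{lemma}

\begin{proof}
We may assume that $\|y\|_v=1$. Let $v\notin\Sigma$ and $\nu\geqslant1$. Then $\delta_v(P)\leqslant q_v^{-\nu}$ says that $P\bmod\fp_v^\nu$ is a point of $Z_i$. The inequality $\dist_v(y,V_z)\leqslant q_v^{-\nu}$ says that it is a point of $Z_i$ lying over $z\bmod\fp_v^\nu$. If $\delta_v(P)=q_v^{-\mu}$ with $1\leqslant\mu\leqslant\infty$, take for $w_v$ a Hensel lift of the image of $P\bmod\fp_v^\mu$ in $C_i$. If $\delta_v(P)=1$, any $w_v$ will do.

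Let $v\in\Sigma$, and choose $w_v$ to minimise $\dist_v(y,V_{w_v})$. As $Z_i$ is smooth and $g_i$ generates its ideal sheaf, the implicit function theorem and compactness show that this minimum is $\asymp\delta_v(P)$. The upper bound now follows from the triangle inequality. The analytic map $Z_i(k_v)\to C_i(k_v)$ of compact manifolds is Lipschitz. So $\dist_v(z,w_v)\ll\dist_v(y,V_z)+\dist_v(y,V_{w_v})$, which gives the lower bound.
\end{proof}

For $\nu\geqslant1$ fix a maximal set $\mathcal N_v(\nu)\subset C_i(k_v)$ whose points have mutual distances greater than $q_v^{-\nu}$. For $w\in C_i(k_v)$ and $j\geqslant0$ we have
\begin{equation}\label{eq:net}
\#\{z\in\mathcal N_v(\nu):\dist_v(z,w)\leqslant q_v^{j-\nu}\}\ll_v\begin{cases}1&\text{if }j=0,\\3q_v^j&\text{if }j\geqslant1.\end{cases}
\end{equation}
For $v\in\Sigma$ this holds because $C_i(k_v)$ is a compact $k_v$-analytic curve. For $v\notin\Sigma$ the set $\mathcal N_v(\nu)$ represents the points of $C_i$ modulo $\fp_v^\nu$, and we use Hensel's lemma and Hasse's bound.

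\subsection{Tubes}

\begin{definition}
A \emph{level} is a family $\bn=(\nu_v)_v$ of non-negative integers, indexed by all places and almost all zero. Its size is $|\bn|=\prod_vq_v^{\nu_v}$. A \emph{tube} $\bz$ consists of a level $\bn$ and a point $z_v\in\mathcal N_v(\nu_v)$ for each $v$ with $\nu_v>0$. We put $|\bz|=|\bn|$ and
$$\|y\|_{\bz,v}=\max\left(\|y\|_v,\ q_v^{\nu_v}\dist_v(y,V_{z_v})\right),\qquad H_\bz(y)=\prod_v\|y\|_{\bz,v},$$
where $\|y\|_{\bz,v}=\|y\|_v$ if $\nu_v=0$.
\end{definition}

Non-zero ideals of $\cO$ are regarded as levels. There are $O(Q)$ levels of size at most $Q$, and the divisor bound holds for levels as it does for ideals.

The \emph{level of a point} $P\in(\PP^4\setminus Z_i)(k)$ is $\mathbf m(P)=(\mu_v)$, where $\mu_v$ is the largest integer with $\delta_v(P)\leqslant q_v^{-\mu_v}$. We put $\mu_v=0$ instead if $\delta_v(P)>1$ or $C_i(k_v)=\varnothing$. In all cases $\delta_v(P)\asymp_vq_v^{-\mu_v}$, so that $|\mathbf m(P)|\asymp Q_i(P)$.

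\begin{lemma}\label{le:counttubes}
There are $O(Q^2)$ tubes with $|\bz|\leqslant Q$. For $v\in\Sigma$, only $O(q_v^{-\nu}Q^2)$ of them have $\nu_v\geqslant\nu$.
\end{lemma}

\begin{proof}
By Hasse's bound, the number of tubes of level $\bn$ is
$$\ll|\bn|\prod_{v\notin\Sigma,\ \nu_v>0}(1+3q_v^{-1/2}).$$
The product has bounded mean value, and does not involve the places of $\Sigma$.
\end{proof}

\subsection{Geometry of numbers}
Consider a family $(N_v)$ of norms on the spaces $k_v^5$ of the following kind. For finite $v$, the norm $N_v$ is the maximum norm in some basis, which is the standard basis for almost all $v$. For infinite $v$, the function $N_v^{1/d_v}$ is a norm within a factor $2$ of a Euclidean or Hermitian one. The norms of a tube are of this kind. Put
$$\Lambda=\{y\in k^5:N_v(y)\leqslant1\text{ for }v\nmid\infty\},\qquad\cB(R)=\{y\in k_\infty^5:N_v(y)\leqslant R^{d_v/d}\text{ for }v\mid\infty\}.$$
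Let $\lambda_1\leqslant\dots\leqslant\lambda_5$ be the successive minima over $k$ of the height $\prod_vN_v$. A non-zero vector of $\Lambda\cap\cB(R)$ has height at most $R$.

Every semialgebraic set used below is defined by a bounded number of polynomials of bounded degree, and implied constants may depend on these bounds.

\begin{lemma}\label{le:gon}
The following hold uniformly in $(N_v)$.
\begin{enumerate}
\item A line of height $h$ contains a non-zero vector of $\Lambda\cap\cB(O(h))$. It contains $O(R/h)$ non-zero vectors of $\Lambda\cap\cB(R)$.
\item We have $\lambda_1\cdots\lambda_5\asymp\covol(\Lambda)/\vol\cB(1)$ and $\#(\Lambda\cap\cB(R))\asymp\prod_j\max(1,R/\lambda_j)$.
\item The minima $\lambda_j^*$ of the dual norms satisfy $\lambda_j^*\lambda_{6-j}\asymp1$.
\item If $\Gamma$ is a coset of a subgroup of finite index in $\Lambda$, and $\cR\subset\cB(R)$ is semialgebraic, then
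\begin{equation}\label{eq:davenport}
\left|\#(\Gamma\cap\cR)-\frac{\vol\cR}{\covol\Gamma}\right|\ll\max_{0\leqslant m<5d}\ \prod_{l=1}^m\left(\frac R{\lambda_{\lceil l/d\rceil}}\right)^{1/d}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the finiteness of the class number and the unit theorem. Note that $\cB(R)=R^{1/d}\cB(1)$. Multiplying the vectors from (1) by an integral basis of $k$, we see that the $l$-th minimum of the $\ZZ$-lattice $\Lambda$ with respect to $\cB(1)$ is $\asymp\lambda_{\lceil l/d\rceil}^{1/d}$.

Any lattice has a basis in which the $l$-th coordinate of a point of $\cB(R)$ is $\ll R^{1/d}$ divided by the $l$-th minimum. Together with Minkowski's second theorem this gives (2). Part (3) is Mahler's transference theorem for the trace pairing. See \cite[Ch.~VIII]{Cassels} for these results.

For (4), choose such a basis of the subgroup, whose minima are at least those of $\Lambda$. Then apply Davenport's lemma \cite{Davenport} (see also \cite{BW}), which bounds the error by $1$ plus the volumes of the proper coordinate projections.
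\end{proof}

For a tube $\bz$ we write $\Lambda_\bz$ and $\cB_\bz(R)$. The norms $\|\cdot\|_{\bz,v}$ stretch $5-i$ directions, so $\lambda_1\cdots\lambda_5\asymp|\bz|^{5-i}$. When $|\bz|\sim Q$ we put
$$R_0=Q^{(5-i)/5},\qquad\xi(\bz)=\prod_{j=1}^5\max(1,R_0/\lambda_j).$$
Thus $\xi(\bz)$ measures the skewness of the tube, and $\vol\cB_\bz(TR_0)/\covol\Lambda_\bz\asymp T^5$.

\subsection{The mean discrepancy}
Let $D(\bz,R)$ be the supremum of the left side of \eqref{eq:davenport} for the tube $\bz$. It is taken over all $\Gamma$, and over all $\cR\subset\cB_\bz(R)$ which contain no zero of $g_i$. For $|\bz|\sim Q$ and $T\geqslant1$, Lemma \ref{le:gon} gives
\begin{equation}\label{eq:Dxi}
D(\bz,TR_0)\ll T^{5-1/d}\xi(\bz).
\end{equation}

\begin{theorem}\label{thm:disc}
For $i=1,2$ and $Q,T\geqslant1$ we have
$$\sum_{|\bz|\sim Q}D(\bz,TR_0)\ll Q^2T^{5-1/d}\cL(Q)+Q^{9/5}T^5 .$$
\end{theorem}

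\begin{corollary}\label{co:upper}
Let $Q\geqslant1$ and $B\gg Q^2$. The number of $P\in U(k)$ with $H(P)\leqslant B$ and $Q_i(P)\asymp Q$ is
$$\ll B+B\,(Q^2/B)^{1/(5d)}\cL(Q).$$
If we also require $\delta_v(P)\leqslant\delta$ for a given $v\in\Sigma$, then the first term may be replaced by $B(\delta+Q^{-1/5})$.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{co:upper} assuming Theorem \ref{thm:disc} for the same $i$]
Given $P=[y]$, choose a tube $\bz$ of level $\mathbf m(P)$ with $\dist_v(z_v,w_v)\leqslant q_v^{-\mu_v}$, where $w_v$ is as in Lemma \ref{le:dist}. Then $|\bz|\asymp Q$. By that lemma and \eqref{eq:HQ},
$$H_\bz(y)\asymp H_i(P)\ll(BQ^{3-i})^{1/5}.$$
So $P$ has a representative in $\Lambda_\bz\cap\cB_\bz(TR_0)$, where $T\asymp(B/Q^2)^{1/5}$ and $T\geqslant1$. Each tube therefore accounts for $O(T^5)+D(\bz,TR_0)$ points. Now sum over $\bz$, using Lemma \ref{le:counttubes} and $Q^2T^5\asymp B$.
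\end{proof}

By \eqref{eq:Dxi} we may assume that $Q$ is large when proving Theorem \ref{thm:disc}.

\section{Tubes around the curve}\label{se:curve}
In this section $i=1$, and all ideals are prime to $\Sigma$. Put $F=Q^{1/5}$ and
$$\mathcal C=\{c\in\cO^5\setminus\{0\}:\|c\|_v\leqslant F^{d_v/d}\text{ for }v\mid\infty\}.$$
We regard $c\in\mathcal C$ as a linear form. Let $\rho_c(\fq)$ be the number of points of $C$ modulo $\fq$ at which $c$ vanishes. This is a multiplicative function of $\fq$. Define
$$M(c)=\sup_{1\leqslant Y\leqslant Q}\frac1Y\sum_{\N\fq\leqslant Y}\rho_c(\fq).$$

\begin{proposition}\label{prop:moment}
We have $\sum_{c\in\mathcal C}M(c)^2\ll F^5\cL(Q)$.
\end{proposition}

We shall use the following consequence of the product formula. In a region of $k_\infty$ given by $|x-x_v|_v\leqslant r_v$ for $v\mid\infty$, a residue class modulo any non-zero ideal $\mathfrak a\subset\cO$ has
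\begin{equation}\label{eq:box}
\ll1+(\N\mathfrak a)^{-1}\prod_{v\mid\infty}r_v
\end{equation}
elements.

\begin{proof}[Proof of Theorem \ref{thm:disc} for $i=1$ assuming Proposition \ref{prop:moment}]
By \eqref{eq:Dxi} it suffices to show that $\sum_{|\bz|\sim Q}\xi(\bz)\ll Q^2\cL(Q)$.

Let $u_v$ be a unit vector spanning $V_{z_v}$. The dual of $\|\cdot\|_{\bz,v}$ is $\asymp_vq_v^{-\nu_v}N_v'$, where
$$N_v'(c)=\max\left(\|c\|_v,\ q_v^{\nu_v}|c(u_v)|_v\right).$$
So the minima of $(N_v')$ are $\lambda_j'\asymp Q/\lambda_{6-j}$. Since $\lambda_1\cdots\lambda_5\asymp R_0^5$, we obtain
$$\xi(\bz)\asymp\prod_j\max(1,\lambda_j/R_0)\asymp\prod_j\max(1,F/\lambda_j').$$
Say that $c$ \emph{kills} $\bz$ if $|c(u_v)|_v\leqslant q_v^{-\nu_v}F_v$ whenever $\nu_v>0$. Here $F_v=1$ for finite $v$, and $F_v=F^{d_v/d}$ for infinite $v$. By Lemma \ref{le:gon}(2),
$$\xi(\bz)\ll1+\#\{c\in\mathcal C:c\text{ kills }\bz\}.$$
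The term $1$ contributes $O(Q^2)$.

Let $\bz'$ be the part of $\bz$ supported on $\Sigma$. Given $c$ and $\bz'$, there are at most $M(c)Q/|\bz'|$ choices for the rest of a tube $\bz$ killed by $c$.

Choose $v\in\Sigma$ with $q_v^{\nu_v}\geqslant|\bz'|^{1/\#\Sigma}$. Fix all coordinates of $c$ except one whose coefficient in $c(u_v)$ is largest. By \eqref{eq:box}, the number of $c\in\mathcal C$ which kill $\bz'$ is
$$\ll F^5(q_v^{-\nu_v}+F^{-1})\ll F^5|\bz'|^{-2\gamma}$$
for a constant $\gamma>0$, because $|\bz'|\leqslant F^5$. Cauchy's inequality and Proposition \ref{prop:moment} now show that
$$\sum_{|\bz|\leqslant Q}\#\{c\in\mathcal C:c\text{ kills }\bz\}\ll QF^5\cL(Q)\sum_{\bz'}|\bz'|^{-1-\gamma}.$$
There are $O(|\bn|)$ tubes $\bz'$ of level $\bn$, and $\sum|\bn|^{-\gamma}$ converges when $\bn$ runs over the levels supported on $\Sigma$. As $F^5=Q$, the proof is complete.
\end{proof}

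\subsection{Local estimates}

\begin{lemma}\label{le:rho}
Let $\fp\notin\Sigma$ have norm $q$, and let $\fp^t$ be the exact power of $\fp$ dividing $c$. Then $\rho_c(\fp^\nu)\leqslant3q^\nu$ for all $\nu$, and
$$\rho_c(\fp^\nu)\leqslant5q^{\nu-\lceil(\nu-t)/5\rceil}\qquad\text{for }\nu>t.$$
If $t=0$ and $c\bmod\fp$ is not tangent to $C$ at an $\mathbb F_q$-point, then $\rho_c(\fp^\nu)=\rho_c(\fp)$ for all $\nu\geqslant1$.
\end{lemma}

\begin{proof}
The first and last statements follow from Hasse's bound and Hensel's lemma. For the second, divide $c$ by the $t$-th power of a uniformiser. The reduction of the resulting form cuts out a divisor of degree $5$.

Consider the residue disc of an $\mathbb F_q$-point of multiplicity $m\geqslant1$ in this divisor. By Weierstrass preparation, the form is there a unit times a monic polynomial of degree $m$ in a local parameter. If this polynomial has absolute value at most $q^{t-\nu}$, then the parameter is within $q^{(t-\nu)/m}$ of a root. So it lies in one of at most $m$ classes modulo $\fp^{\lceil(\nu-t)/m\rceil}$. The multiplicities $m$ add up to at most $5$.
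\end{proof}

\subsection{Proof of Proposition \ref{prop:moment}}
Let $\fe$ be the part prime to $\Sigma$ of the ideal generated by the coordinates of $c$. We claim that
\begin{equation}\label{eq:cheb}
\sum_{\N\fp^\nu\leqslant x}\rho_c(\fp^\nu)\log\N\fp^\nu\ll x\,(\N\fe)^\ve .
\end{equation}
For $\fp\nmid\fe$ and $\nu\leqslant5$, use $\rho_c(\fp^\nu)\leqslant5q^{\nu-1}$ and Chebyshev's estimate. In all other cases use $\rho_c(\fp^\nu)\leqslant x\rho_c(\fp^\nu)q^{-\nu}$. By Lemma \ref{le:rho}, the sum over these $\nu$ is $O(xq^{-2}\log q)$ if $\fp\nmid\fe$, and $O(xt^2\log q)$ if $\fp\mid\fe$. This proves \eqref{eq:cheb}.

We now argue as in \cite[Theorem 01]{HT}. Insert the inequality
$$\log eY\leqslant\frac Y{\N\fq}+\sum_{\fp^\nu\parallel\fq}\log\N\fp^\nu$$
into the sum over $\fq$, and apply \eqref{eq:cheb}. This gives
$$\frac1Y\sum_{\N\fq\leqslant Y}\rho_c(\fq)\ll\frac{(\N\fe)^\ve}{\log eY}\prod_{\N\fp\leqslant Y}\sigma_\fp,\qquad\text{where }\sigma_\fp=\sum_{\nu\geqslant0}\frac{\rho_c(\fp^\nu)}{q^\nu}.$$
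The primes dividing $\fe$ contribute $O((\N\fe)^\ve)$ to the product. For $\fp\nmid\fe$ we have $\sigma_\fp\leqslant1+25/(q-1)$, and $\sigma_\fp=1+\rho_c(\fp)/(q-1)$ when there is no tangency.

As $c$ runs over $\mathbb F_q^5$, the mean of $\rho_c(\fp)$ is $\#C(\mathbb F_q)/q=1+O(q^{-1/2})$, and tangency occurs with frequency $O(1/q)$. Hence for $\fp\nmid\fe$ we have $\sigma_\fp^4\leqslant1+\phi_\fp(c)/q$, where $\phi_\fp$ is a non-negative function on $\mathbb F_q^5$ with mean $4+O(q^{-1/2})$. Moreover $\phi_\fp\leqslant K$ for an absolute constant $K$. It follows that
$$M(c)^4\ll\N\fe\cdot\Psi(c),\qquad\text{where }\Psi(c)=\sup_{1\leqslant Y\leqslant Q}\frac1{(\log eY)^4}\prod_{\N\fp\leqslant Y}\left(1+\frac{\phi_\fp(c)}{\N\fp}\right).$$
Since $\N\fe\leqslant F$, the bound \eqref{eq:box} gives $\sum_c\N\fe\ll F^5\sum_\fe(\N\fe)^{-4}\ll F^5$. By Cauchy's inequality it remains to prove that $\sum_c\Psi(c)\ll F^5\cL(Q)$.

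Define $Y_0$ by $\log Y_0=\log Q/(\log\log Q)^2$. The primes of norm in $(Y_0,Q]$ contribute a factor $O(\cL(Q))$, so we may assume that $Y\leqslant Y_0$. At the cost of a constant we may also restrict $Y$ to $O(\log\log Q)$ values of the form $Y_0^{2^{-j}}$.

For each such $Y$, expand the product as $\sum_{\mathfrak a}\phi_{\mathfrak a}(c)/\N\mathfrak a$. Here $\mathfrak a$ is squarefree and $\phi_{\mathfrak a}=\prod_{\fp\mid\mathfrak a}\phi_\fp$. By \eqref{eq:box}, the terms with $\N\mathfrak a\leqslant F$ contribute
$$\ll F^5\prod_{\N\fp\leqslant Y}\left(1+\frac4{\N\fp}+O(\N\fp^{-3/2})\right)\ll F^5(\log eY)^4$$
to the sum over $c$. For the other terms we use Rankin's trick with $s=1/\log Y_0$. For each $c$ they add up to at most
$$F^{-s}\prod_{\N\fp\leqslant Y_0}\left(1+\frac{eK}{\N\fp}\right)\ll\exp\left(-\tfrac15(\log\log Q)^2\right)(\log Q)^{eK}\ll1 .$$
This proves the proposition. \qed

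\section{Tubes around the scroll}\label{se:scroll}
In this section $i=2$, so that $R_0=Q^{3/5}$. Corollary \ref{co:upper} is now available for $Q_1$. We also use the fact that a curve of genus one has $O(x^\ve)$ rational points of height at most $x$. This follows from the Mordell--Weil theorem and the quadraticity of the canonical height \cite{Serre}.

For $|\bz|\sim Q$, let $W_\bz\subset k^5$ be the span of the vectors with $H_\bz(y)\leqslant R_0$. Call $\bz$ \emph{degenerate} if $W_\bz\neq0$ and $\PP(W_\bz)\subset S$.

\begin{proposition}\label{prop:nondeg}
The sum of $\xi(\bz)$ over the non-degenerate tubes with $|\bz|\sim Q$ is $O(Q^2\cL(Q))$.
\end{proposition}

\begin{proposition}\label{prop:deg}
For $T\geqslant1$, the sum of $D(\bz,TR_0)$ over the degenerate tubes with $|\bz|\sim Q$ is
$$\ll Q^{9/5+\ve}T^{5-1/d}+Q^{8/5+\ve}T^5 .$$
\end{proposition}

Together with \eqref{eq:Dxi}, these two propositions prove Theorem \ref{thm:disc} for $i=2$.

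\subsection{Proof of Proposition \ref{prop:nondeg}}
\textbf{Step I: from tubes to points.} If $W_\bz=0$ then $\xi(\bz)=1$, and these tubes contribute $O(Q^2)$.

Otherwise choose a basis $(y_j)$ of $W_\bz$ with $y_j\in\Lambda_\bz\cap\cB_\bz(O(\lambda_j))$, and an integral basis $(\beta_l)$ of $k$. Consider the vectors $\sum a_{jl}\beta_ly_j$ with integers $0\leqslant a_{jl}\leqslant5(R_0/\lambda_j)^{1/d}$. There are at least $\xi(\bz)$ of them, and they lie in $\Lambda_\bz\cap\cB_\bz(KR_0)$ for a constant $K$.

One of the cubics defining $S$ does not vanish on $W_\bz$. Each $a_{jl}$ takes at least six values, so this cubic vanishes at no more than half of our vectors. By Lemma \ref{le:gon}(1), a point $P$ is represented by $O(R_0/H_\bz(P))$ of them. Hence
\begin{equation}\label{eq:xipoints}
\xi(\bz)\ll\sum_{\substack{P\in(\PP^4\setminus S)(k)\\H_\bz(P)\leqslant KR_0}}\left(\frac{R_0}{H_\bz(P)}\right)^3 .
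\end{equation}
We have raised the exponent from $1$ to $3$ to make the sums in Step II converge.

\textbf{Step II: the sum over tubes for a fixed point.} Fix $P$, and let $\mathbf m=\mathbf m(P)$. Any level can be written uniquely as $\bn=\mathbf m+\ba-\bb$, where $\ba,\bb$ are levels with disjoint supports and $\bb\leqslant\mathbf m$. For a tube of level $\bn$, Lemma \ref{le:dist} gives
$$H_\bz(P)\asymp H_2(P)\prod_{\nu_v>0}\max\left(q_v^{a_v},\ q_v^{\nu_v}\dist_v(z_v,w_v)\right).$$
By \eqref{eq:net},
$$\sum_{z\in\mathcal N_v(\nu_v)}\max\left(q_v^{a_v},\ q_v^{\nu_v}\dist_v(z,w_v)\right)^{-3}\ll_v\begin{cases}1+4q_v^{-2}&\text{if }a_v=0,\\4q_v^{-2a_v}&\text{if }a_v>0.\end{cases}$$
The product of these bounds is $O(|\ba|^{-3/2})$. So the sum of the right side of \eqref{eq:xipoints} over all $\bz$ with $|\bz|\sim Q$ is
\begin{equation}\label{eq:triple}
\ll\sum_\ba|\ba|^{-3/2}\sum_{\substack{P\in(X\setminus E_2)(k)\\H_2(P)\ll R_0/|\ba|}}\left(\frac{R_0}{H_2(P)}\right)^3\#\left\{\bb\leqslant\mathbf m(P):Q_2(P)\asymp\frac{Q|\bb|}{|\ba|}\right\}.
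\end{equation}
Every point in this sum has $|\mathbf m(P)|\asymp Q_2(P)\leqslant H_2(P)^3\ll Q^2$.

\textbf{Step III: points of $E_1$.} A curve contracted by $\pi_2$ is rational and is not contracted by $\pi_1$. As $C$ has genus one, such a curve cannot lie in $E_1$. So $L_2$ is ample on $E_1$, and $H_1\ll H_2^{O(1)}$ there. Hence the points of $E_1(k)$ with $H_2\leqslant R$ lie over $O(R^\ve)$ points of $C(k)$.

The restriction of $L_2$ to a fibre of $E_1\to C$ is $\cO_{\PP^2}(1)$, so $\pi_2$ maps the fibre isomorphically onto a plane. Any plane has $O(R^3)$ points of height at most $R$, as one sees by projecting it isomorphically onto three of the coordinates. Thus $E_1$ has $O(R^{3+\ve})$ points with $H_2\leqslant R$. By the divisor bound they contribute $O(R_0^3Q^\ve)=O(Q^{9/5+\ve})$ to \eqref{eq:triple}.

\textbf{Step IV: points of $U$.} Put $s=1/\log\log Q$. The level $\mathbf m(P)$ is supported on $O(\log Q)$ places. Separating those with $q_v\leqslant\log Q$ from the rest, we find that $\sum_{\mu_v>0}q_v^{s-1}\ll\log\log\log Q$. So for $L\geqslant1$,
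\begin{equation}\label{eq:divisors}
\#\{\bb\leqslant\mathbf m(P):|\bb|\leqslant L\}\leqslant L^{1-s}\prod_{\mu_v>0}(1-q_v^{s-1})^{-1}\ll L^{1-s}\cL(Q).
\end{equation}

Fix $\ba$, and restrict to $|\bb|\sim L$ and $H_2(P)\sim R$, where $L$ and $R$ are powers of $2$. Put $Q'=QL/|\ba|$. Then $Q_2(P)\asymp Q'$, and \eqref{eq:HQ} gives
$$H(P)\asymp R^5/Q',\qquad Q_1(P)\asymp R^5/Q'^2 .$$
Now $R^5\ll Q^3|\ba|^{-5}\leqslant Q'^3$. Therefore $Q_1(P)\ll Q_2(P)$, which means that $Q_1(P)^2\ll H(P)$. Corollary \ref{co:upper} for $i=1$ shows that there are $O(\cL(Q)R^5/Q')$ such points.

By \eqref{eq:divisors}, the contribution of $U$ to \eqref{eq:triple} is
$$\ll\cL(Q)\sum_\ba|\ba|^{-3/2}\sum_LL^{1-s}\sum_{R\ll R_0/|\ba|}\frac{R_0^3R^2|\ba|}{QL}\ll\cL(Q)\frac{R_0^5}Q\sum_\ba|\ba|^{-5/2}\sum_LL^{-s}.$$
Since $R_0^5=Q^3$ and $\sum_LL^{-s}\ll\log\log Q$, this is $O(Q^2\cL(Q))$. \qed

\subsection{Proof of Proposition \ref{prop:deg}}
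Let $\bz$ be degenerate. A projective space has no non-constant morphism to $C_2$, so $W_\bz\subset V_w$ for some $w\in C_2(k)$. The point $w$ is the image of a point of $S(k)$ of height at most $R_0$. So there are $O(Q^\ve)$ possibilities for $w$.

Put $e_v=\max(1,q_v^{\nu_v}\dist_v(z_v,w))$, with $e_v=1$ if $\nu_v=0$, and let $e(\bz)=\prod_ve_v$. Lemma \ref{le:dist} shows that
\begin{equation}\label{eq:online}
\|y\|_{\bz,v}\asymp_ve_v\|y\|_v\qquad\text{for }y\in V_w .
\end{equation}
In particular $e(\bz)\ll\lambda_1\leqslant R_0$. For fixed $w$ and $\nu_v$, the bound \eqref{eq:net} gives $\sum_{z_v}e_v^{-1}\ll_v3(\nu_v+1)$. Summing over $w$ and over the $O(Q)$ levels, we obtain
\begin{equation}\label{eq:sume}
\sum_{\bz\text{ degenerate}}e(\bz)^{-1}\ll Q^{1+\ve}.
\end{equation}
So there are $O(Q^{8/5+\ve})$ degenerate tubes. We distinguish three cases.

Suppose first that $\dim W_\bz=1$. Then $\xi(\bz)=R_0/\lambda_1\ll R_0/e(\bz)$. By \eqref{eq:Dxi} and \eqref{eq:sume}, these tubes contribute $O(Q^{8/5+\ve}T^{5-1/d})$.

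Suppose next that $W_\bz=V_w$ and $\lambda_3>TR_0$. Then every vector of $\Lambda_\bz\cap\cB_\bz(TR_0)$ is a zero of $g_2$. So the sets $\Gamma\cap\cR$ in the definition of $D$ are empty, and $D(\bz,TR_0)\ll T^5$. These tubes contribute $O(Q^{8/5+\ve}T^5)$.

Suppose finally that $W_\bz=V_w$ and $R_0<\lambda_3\leqslant TR_0$. In \eqref{eq:davenport} the first $3d$ factors are at least $1$, and each of the others is at most $T^{1/d}$. Hence
\begin{equation}\label{eq:three}
D(\bz,TR_0)\ll T^{5-1/d}\frac{R_0^3}{\lambda_1\lambda_2\lambda_3}.
\end{equation}
Let $y_1,y_2,y_3$ be independent vectors attaining the first three minima, so that $y_1,y_2$ span $V_w$. The triangle inequality gives
$$\dist_v(y_3,V_w)\ll_v\max\left(\dist_v(y_3,V_{z_v}),\ \|y_3\|_v\dist_v(z_v,w)\right)\leqslant q_v^{-\nu_v}e_v\|y_3\|_{\bz,v}.$$
The resulting bound also holds when $\nu_v=0$. Combining it with \eqref{eq:online}, we get
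$$\|y_1\wedge y_2\wedge y_3\|_v\leqslant\|y_1\|_v\|y_2\|_v\dist_v(y_3,V_w)\ll_vq_v^{-\nu_v}e_v^{-1}\prod_{j=1}^3\|y_j\|_{\bz,v}.$$
The product over $v$ of the left side is at least $1$. Therefore $\lambda_1\lambda_2\lambda_3\gg Qe(\bz)$. By \eqref{eq:sume} and \eqref{eq:three}, these tubes contribute $O(Q^{9/5+\ve}T^{5-1/d})$. \qed

\section{Asymptotic formulas}\label{se:asymp}

\subsection{Reduction to elementary sets}
Sum Corollary \ref{co:upper} over dyadic $Q$. For $i=1,2$, and uniformly in $0\leqslant a\leqslant b\leqslant\frac12$, this gives
\begin{equation}\label{eq:range}
\#\{P\in U(k):H(P)\leqslant B,\ B^a\ll Q_i(P)\leqslant B^b\}\ll(b-a)B\log B+B\cL(B).
\end{equation}
In the same way, for $v\in\Sigma$,
\begin{equation}\label{eq:tight}
\#\{P\in U(k):H(P)\leqslant B,\ Q_i(P)\leqslant B^{1/2},\ \delta_v(P)\leqslant\delta\}\ll\delta B\log B+B\cL(B).
\end{equation}
Since $\min(Q_1,Q_2)\leqslant H^{1/2}$, the bound \eqref{eq:range} implies that
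\begin{equation}\label{eq:total}
\#\{P\in U(k):H(P)\leqslant B\}\ll B\log(2+B)\qquad\text{for all }B>0 .
\end{equation}

Fix $i$. Call a set $\Omega=\prod_{v\in\Sigma}\Omega_v\times\prod_{v\notin\Sigma}X(k_v)$ \emph{elementary} if each $\Omega_v$ is relatively compact in $(\PP^4\setminus Z_i)(k_v)$ and the following hold. For infinite $v$, the set $\Omega_v$ is semialgebraic. For finite $v\in\Sigma$, it is compact and open, and $\delta_v$ is constant on it.

\begin{proposition}\label{prop:elementary}
Let $\Omega$ be elementary and $0<a<b<\frac12$. Then
\begin{equation}\label{eq:half}
\#\{P\in U(k)\cap\Omega:H(P)\leqslant B,\ B^a<Q_i(P)\leqslant B^b\}=\left(\tfrac{b-a}5\tau(\Omega)+o(1)\right)B\log B.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:joint} and the Main Theorem assuming Proposition \ref{prop:elementary}]
Fix $i$ and $0<a<b<\frac12$. Give mass $(B\log B)^{-1}$ to each $P\in U(k)$ with $H(P)\leqslant B$ and $B^a<Q_i(P)\leqslant B^b$. By \eqref{eq:total}, the resulting measures on the compact space $X(\mathbf A_k)$ are bounded. Consider any weak limit point.

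By \eqref{eq:tight}, it gives no mass to the set where $P_v\in E_i$, for any $v\in\Sigma$. By Proposition \ref{prop:elementary}, it agrees with $\frac{b-a}5\tau$ on continuous functions of $(P_v)_{v\in\Sigma}$ which are supported away from these sets. As $\Sigma$ can be taken arbitrarily large, the limit point equals $\frac{b-a}5\tau$. So \eqref{eq:half} holds whenever $\tau(\partial\Omega)=0$. By \eqref{eq:range} it extends to $a=0$ and to $b=\frac12$.

Taking $i=1$ proves Theorem \ref{thm:joint} for $b\leqslant\frac12$. By \eqref{eq:total}, all but $O(B)$ of the points with $H\leqslant B$ satisfy $B/\log B\leqslant Q_1Q_2\leqslant B$. For $a\geqslant\frac12$, the bound \eqref{eq:range} then shows that the conditions
$$B^a<Q_1\leqslant B^b\qquad\text{and}\qquad B^{1-b}<Q_2\leqslant B^{1-a}$$
select the same points, apart from $o(B\log B)$ exceptions. So the case $i=2$ proves Theorem \ref{thm:joint} for $a\geqslant\frac12$. The general case follows by addition.

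A point with $H\leqslant B$ and $Q_1\notin(1,B]$ has $\min(Q_1,Q_2)\leqslant1$. By \eqref{eq:range} there are $o(B\log B)$ such points. This proves the Main Theorem for the height \eqref{eq:heights}. Equidistribution for one adelic metric implies the statement for all of them, by \cite[Proposition 3.3]{Peyre}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:elementary}}
Implied constants may now depend on $\Omega,a,b$. The ideals $\fq,\fl,\fe,\fg$ below are prime to $\Sigma$.

Let $\fq(P)$ be the part of $\mathbf m(P)$ outside $\Sigma$. On $\Omega$ we have $Q_i(P)\asymp\N\fq(P)$. As the main term is continuous in $a$ and $b$, it suffices to count the points with $B^a<\N\fq(P)\leqslant B^b$.

\textbf{Step I: passage to lattices.} We lift points to vectors as in \cite{Schanuel}. Choose integral ideals $\mathfrak c$ supported on $\Sigma$ which represent the class group.

Fix an infinite place $v_0$. The units modulo torsion act as a lattice of translations on the coordinates $\log(\|y\|_v^{1/d_v}/\|y\|_{v_0}^{1/d_{v_0}})$, where $v$ runs over the other infinite places. Choose a bounded fundamental domain which is a finite union of boxes. Its preimage $\mathcal F\subset k_\infty^5$ is a semialgebraic cone. Let $w_k$ be the number of roots of unity in $k$. Every rational point has exactly $w_k$ representatives $y\in\mathcal F$ whose coordinates generate one of the ideals $\mathfrak c$.

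Fix $\mathfrak c$ and $\fq$. We must count $y\in\cO^5$ subject to three conditions.
\begin{enumerate}
\item At each finite $v\in\Sigma$, the coordinates of $y$ generate $\mathfrak c\cO_v$ and $[y]\in\Omega_v$. This is a congruence condition to a fixed modulus supported on $\Sigma$, and it makes $f_v(y)$ constant.
\item The vector $y$ lies in the semialgebraic set $\cR_\fq\subset\mathcal F$ defined by
$$[y]\in\Omega_v\cap U(k_v)\quad\text{for }v\mid\infty,\qquad\prod_{v\mid\infty}f_v(y)\leqslant c_0B(\N\fq)^{3-i}.$$
Here $c_0^{-1}$ is the product of the constants $f_v(y)$ in (1).
\item The vector $y$ is primitive outside $\Sigma$, and $\fq([y])=\fq$.
\end{enumerate}
For every tube $\bz$ whose level is prime to $\Sigma$ we have
\begin{equation}\label{eq:region}
\cR_\fq\subset\cB_\bz\left(O\big((B(\N\fq)^{3-i})^{1/5}\big)\right).
\end{equation}
By Lemma \ref{le:dist}, a vector $y\in\cO^5$ which is primitive outside $\Sigma$ lies in $\Lambda_\bz$ for exactly one tube of level $\fq\fl$ if $\fq\fl\mid\fq([y])$, and for none otherwise. So the indicator function of (3) is
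\begin{equation}\label{eq:mobius}
\sum_{\fl,\fe}\mu(\fl)\mu(\fe)\sum_{\bz\text{ of level }\fq\fl}\mathbf 1\left[y\in\Lambda_\bz\cap\fe\cO^5\right].
\end{equation}
Put $\eta=\min(a,\frac12-b)$ and $G=B^{\eta/(20d)}$.

\textbf{Step II: large moduli.} We bound the terms of \eqref{eq:mobius} with $\max(\N\fl,\N\fe)>G$, summed over $y$ and $\fq$.

Let the coordinates of $y$ generate $\mathfrak c\fg$, and put $P=[y]\in U(k)$. A non-zero term has $\fe\mid\fg$, and $\fq\fl\mid\fg\,\fq(P)$ by Lemma \ref{le:dist}. By that lemma, \eqref{eq:net} and the divisor bound, $y$ occurs for $O(B^\ve\N\fg)$ choices of $(\fq,\fl,\fe,\bz)$. The pair $(P,\fg)$ determines $y$ up to $O(1)$ choices. Moreover
$$H_i(P)^5(\N\fg)^5\ll B(\N\fq)^{3-i},\qquad Q_i(P)\gg\N(\fq\fl)/\N\fg .$$
By \eqref{eq:HQ} this forces $H(P)\ll B(\N\fg)^{-3}(\N\fl)^{-1}$. So \eqref{eq:total} bounds the total contribution by
$$B^{1+\ve}\left(\sum_\fg\frac1{G(\N\fg)^2}+\sum_{\N\fg>G}\frac1{(\N\fg)^2}\right)\ll\frac{B^{1+\ve}}G .$$

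The same bound holds for the expected values of these terms, that is, for the volumes divided by the covolumes. Indeed, $\vol\cR_\fq\ll B(\N\fq)^{3-i}$, and there are $O(\N(\fq\fl)^{1+\ve})$ tubes of level $\fq\fl$. Write the squarefree ideal $\fe$ as $\fe_1\fe_2$ with $\fe_1=(\fe,\fq\fl)$. The index of $\Lambda_\bz\cap\fe\cO^5$ in $\cO^5$ is at least $\N(\fq\fl)^{5-i}\N\fe_1(\N\fe_2)^5$. So each triple $(\fq,\fl,\fe)$ contributes
$$\ll B(\N\fq)^{-1+\ve}(\N\fl)^{-2+\ve}(\N\fe_1)^{-1}(\N\fe_2)^{-5}.$$
As $\fe_1\mid\fq\fl$, the sum of this over $\N\fq\leqslant B$ and $\max(\N\fl,\N\fe)>G$ is $O(B^{1+\ve}/G)$.

\textbf{Step III: small moduli.} In the remaining terms we have $B^\eta\leqslant|\bz|\leqslant B^{(1-\eta)/2}$, and each tube occurs $O(G^2)$ times. Each term counts the points of $\cR_\fq$ in $O(1)$ cosets of a subgroup of $\Lambda_\bz$.

Let $|\bz|\sim Q$. By \eqref{eq:region}, this count differs from its expected value by $O(D(\bz,TR_0))$, where $T\asymp(B/Q^2)^{1/5}\gg B^{\eta/5}$. By Theorem \ref{thm:disc}, summed over dyadic $Q$, the total error is
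$$\ll G^2\sum_Q\left(BT^{-1/d}\cL(Q)+BQ^{-1/5}\right)\ll B^{1-\eta/(10d)+\ve}.$$

\textbf{Step IV: the main term.} With a total error $o(B)$, we may now replace every term of \eqref{eq:mobius} by its expected value. For fixed $\mathfrak c$ and $\fq$, these values add up to $\Delta^{-5/2}\vol\cR_\fq$ times the product of the $v$-adic volumes of the sets defined by (1) and (3).

For $v\in\Sigma$ put $\Omega_v(\fq)=\Omega_v$. For $v\notin\Sigma$, let $\Omega_v(\fq)$ be the set where $\delta_v=q_v^{-\operatorname{ord}_v\fq}$. In the coordinates $y=t(1,x)$ we have
$$\mathrm dy=f_v(y)\,|t|_v^{-1}\mathrm dt\,\mathrm d\omega_v .$$
At a finite place, $f_v$ is constant on the set in question, and the volume is $f_v\cdot(1-q_v^{-1})\omega_v(\Omega_v(\fq))$. The product of these constants $f_v$ is $c_0^{-1}(\N\fq)^{i-3}$. At the infinite places, integration over $t$ gives
$$\vol\cR_\fq=2^{r_1}(2\pi)^{r_2}\operatorname{Reg}_k\cdot\frac{c_0B(\N\fq)^{3-i}}5\prod_{v\mid\infty}\omega_v(\Omega_v),$$
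where $(r_1,r_2)$ is the signature of $k$ and $\operatorname{Reg}_k$ is its regulator. Sum over $\mathfrak c$ and divide by $w_k$. By the class number formula, the main term for $\fq$ is
\begin{equation}\label{eq:mainq}
\frac B5\,\kappa\Delta^{-2}\prod_{v\mid\infty}\omega_v(\Omega_v)\prod_{v\nmid\infty}(1-q_v^{-1})\,\omega_v(\Omega_v(\fq)).
\end{equation}

Let $v\notin\Sigma$ and $q=q_v$, and let $m_v(\nu)$ be the $\omega_v$-measure of the set where $\delta_v=q^{-\nu}$. Since $Z_i$ is smooth of dimension $i$ at $v$, we have $m_v(0)=1+q^{-1}+O(q^{-2})$ and
$$m_v(\nu)=\#Z_i(\mathbb F_q)\,q^{-4}(q^{4-i}-1)\,q^{-\nu}=\left(1+O(q^{-1/2})\right)q^{-\nu}\qquad\text{for }\nu\geqslant1 .$$
Consider the Dirichlet series
$$\prod_{v\notin\Sigma}(1-q_v^{-1})\sum_{\nu\geqslant0}m_v(\nu)q_v^{-\nu s}.$$
By these formulas it equals $\prod_{v\notin\Sigma}(1-q_v^{-1-s})^{-1}$ times a series which converges absolutely for $\operatorname{Re}s>-\frac12$. As $E_i(k_v)$ has measure zero, the value of the latter series at $s=0$ is $\prod_{v\notin\Sigma}(1-q_v^{-1})^2\omega_v(X(k_v))$. By convolution, the sum of the coefficients over $\N\fq\leqslant Y$ is
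$$\kappa\prod_{v\in\Sigma,\ v\nmid\infty}(1-q_v^{-1})\prod_{v\notin\Sigma}(1-q_v^{-1})^2\omega_v(X(k_v))\cdot\log Y+O(1).$$
Comparing with \eqref{eq:tau}, we conclude that the sum of \eqref{eq:mainq} over $B^a<\N\fq\leqslant B^b$ is
$$\tfrac{b-a}5\,\tau(\Omega)B\log B+O(B).$$
This proves Proposition \ref{prop:elementary}. \qed

\end{document}
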